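\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\lb}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{A Riemann-Hilbert problem for the Tracy-Widom distribution for every $\beta>0$}
\author{Claude}
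\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the Tracy-Widom distribution for every real $\beta>0$, together with the laws of all the lower eigenvalues, by a Riemann-Hilbert problem. The unknown is a two-component function of a spectral variable $x$ and of the generating variable $z$ of the eigenvalue counts. Its jumps are those of Painlev\'e II, supplemented by the rotation $z\mapsto e^{\pi i\beta}z$ across the real line. The argument of the distribution is only a parameter, and no differential equation enters the formulation. We prove that an explicit growth condition as $z\to\infty$ selects exactly one solution.
\end{abstract}

\section{Introduction}

In the Gaussian $\beta$-ensemble, $n$ real points have the joint density
\begin{equation}
\frac1{Z_n}\prod_{i<j}|\lb_i-\lb_j|^\beta\prod_i e^{-\beta\lb_i^2/4},\qquad\beta>0.
\end{equation}
Ram\'irez, Rider, and Vir\'ag \cite{RRV} proved that the largest of the points $n^{1/6}(\lb_i-2\sqrt n)$ converge in law as $n\to\infty$. Let $E_\beta(j;s)$ be the probability that exactly $j$ points of the limiting process lie in $(s,\infty)$. Then $F_\beta(s)=E_\beta(0;s)$ is the Tracy-Widom distribution.

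For $\beta=2$ and $0\le z<1$, Tracy and Widom \cite{TW} found that
\begin{equation}\label{TW}
\sum_{j\ge0}E_2(j;s)z^j=\exp\left(-\int_s^\infty(\tau-s)u(\tau)^2d\tau\right),
\end{equation}
where $u''=\tau u+2u^3$ and $u\sim\sqrt{1-z}\,{\rm Ai}(\tau)$ at $+\infty$. Related formulas hold for $\beta=1,4$. Behind (\ref{TW}) lies a Riemann-Hilbert (RH) problem with constant jumps. Claeys, Its, and Krasovsky \cite{CIK} showed that this structure persists at critical edges of unitary ensembles. They encode the distribution in such a problem, derive differential equations from the constancy of the jumps, and obtain asymptotics by steepest descent. Their starting point is a Fredholm determinant, which is not available for general $\beta$.

\medskip

For general $\beta$, the distribution is described by a diffusion \cite{RRV}, or by the parabolic equation of Bloemendal and Vir\'ag \cite{BV}. The latter authors solved this equation for $\beta=2,4$ using the Painlev\'e II Lax pair. Rumanov \cite{R1,R2} constructed Lax pairs for even $\beta$ and proposed a Painlev\'e formula for $\beta=6$. That case was developed by Grava, Its, Kapaev, and Mezzadri \cite{GIKM} and completed by Li \cite{Li}. Its and Prokhorov \cite{IP} studied it through the RH problem for the Calogero-Painlev\'e system \cite{BCR}. Finding a counterpart of the Tracy-Widom formulas for all $\beta$ is posed as a problem in \cite[Section 3]{RRV}; see also \cite{Deift}. To our knowledge, no RH characterization of $F_\beta$ has been given for general $\beta$. We give one here.

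\subsection{Statement of results}

Throughout the paper we write
\[
\ka=\beta/2,\qquad q=e^{2\pi i\ka},\qquad t=\ka^{2/3}s,\qquad\theta(x)=\tfrac13x^3-tx,
\]
and
\begin{equation}\label{Lstar}
\Lambda_*(\ell)=\frac{\ell^2}{4\pi\ka}-\frac t\ka\left(\frac\ell{c_*}\right)^{4/3}+\frac\ell2,\qquad c_*=\frac{\sqrt2\,\Gamma(1/4)^2}{3\sqrt\pi}.
\end{equation}
Let $\Sigma$ consist of the real line, oriented to the right, and the four rays $\arg x=\pm\pi/3$, $\pm2\pi/3$, all oriented upwards. The $+$ side is on the left. The unknown is a row vector $\Psi=(\Psi_1,\Psi_2)$.

\subsubsection*{RH problem for $\Psi$}
\begin{itemize}
\item[(a)] $\Psi(x,z)$ is analytic for $x\in\C\setminus\Sigma$, $z\in\C$, and is continuous up to the boundary of each of the six sectors.
\item[(b)] On the rays,
\begin{align*}
&\Psi_+=\Psi_-\begin{pmatrix}1&0\\z-1&1\end{pmatrix},&&\mbox{for }\arg x=\pm\pi/3,\\
&\Psi_+=\Psi_-\begin{pmatrix}1&1\\0&1\end{pmatrix},&&\mbox{for }\arg x=\pm2\pi/3.
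\end{align*}
On the real line,
\[
(\Psi_-V)_1(x,z)=(\Psi_+V)_1(x,z),\qquad(\Psi_-V)_2(x,z)=(\Psi_+V)_2(x,qz),
\]
where $V(x,z)=\begin{pmatrix}1&1\\0&z\end{pmatrix}$ for $x>0$ and $V(x,z)=\begin{pmatrix}z&0\\1-z&1\end{pmatrix}$ for $x<0$.
\item[(c)] As $x\to\infty$, locally uniformly in $z$, we have $\Psi_1=O(1)$ and $\Psi_2=O(x^{\ka-2}e^{\theta(x)})$.
\item[(d)] $\Psi_1(x,1)=1$, and as $\ell\to+\infty$,
\[
\mathsf M(\ell):=\sup_{x>0,\ |z|=e^\ell}|\Psi_1(x,z)|\le\exp\big(\Lambda_*(\ell)+o(\ell)\big).
\]
\end{itemize}

\begin{theorem}\label{main}
For every $\beta>0$ and $s\in\R$, the RH problem for $\Psi$ has exactly one solution, and
\begin{equation}\label{formula}
\lim_{x\to+\infty}\Psi_1(x,z)=\sum_{j\ge0}E_\beta(j;s)z^j .
\end{equation}
In particular $F_\beta(s)=\Psi_1(+\infty,0)$. The solution extends to an entire function of $s$, and so does each $E_\beta(j;s)$.
\end{theorem}

The next result shows that (d) picks out the solution of least growth, with room to spare.

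\begin{theorem}\label{minimal}
For the solution of Theorem \ref{main}, $\ln\mathsf M(\ell)=\Lambda_*(\ell)+o(\ell)$. Any solution of (a)--(c) which is not a constant multiple of it satisfies
\[
\liminf_{\ell\to+\infty}\frac{\ln\mathsf M(\ell)-\Lambda_*(\ell)}\ell\ \ge\ c_\beta:=\min\left(\frac1{12},\frac1{3\beta}\right).
\]
\end{theorem}

\begin{example}
For $\beta=2$ we have $q=1$, and the jump on $\R$ disappears. For fixed $z\in[0,1)$, the substitution $x=-2i\lb$ and a diagonal gauge transformation turn the remaining jumps into those of the Painlev\'e function $u$ in (\ref{TW}), see \cite{FIKN}. Conditions (a)--(c) then say that $\Psi$ is a multiple of the first row of the usual matrix solution. Condition (d) determines the multiple, which is the generating function (\ref{TW}) itself.
\end{example}

\begin{remark}
Theorem \ref{main} is a characterization at a single value of $s$, in the same sense as the RH characterization of a Painlev\'e transcendent. It does not express $F_\beta$ through classical special functions. If $\beta$ is not an even integer, the jump on $\R$ couples different values of $z$, and the problem is operator-valued. Such problems occur in other contexts in \cite{IK}. That quantum isomonodromy equations have monodromy data involving a $q$-shift is familiar from conformal field theory \cite{ILT}. We use no results from that theory.
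\end{remark}

\subsubsection*{Outline for the rest of the paper}
In Section \ref{secflow} we show that solutions of (a)--(c) can be transported in $t$ by the Bloemendal-Vir\'ag equation, in both directions. Section \ref{secdiff} introduces the diffusion and an elliptic $g$-function which governs large $z$. In Section \ref{secex} we construct the solution by steepest descent as $t\to+\infty$. In Section \ref{secun} we prove uniqueness by transporting the bound (d) to large $t$.

\section{Deformation of the RH problem}\label{secflow}

\subsection{Six entire functions}
Denote the values of $\Psi$ in the three sectors of the half-plane $\pm\Im x>0$, from right to left, by $(F,D^\pm)$, $(F^\pm,D^\pm)$, $(F^\pm,B^\pm)$. The jumps on the rays continue these functions to the whole half-plane, and on $\R$ we have $\Psi_\pm V=(F,B^\pm)$. Hence (a) and (b) say precisely that all these functions are entire and that
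\begin{equation}\label{rel}
F=F^\pm+(1-z)D^\pm,\qquad B^\pm=F^\pm+D^\pm,\qquad B^-(x,z)=B^+(x,qz).
\end{equation}
We write $B=B^+$. With $(Qg)(z)=g(qz)$ and $\nabla=z^{-1}(Q-1)$, it follows that
\begin{align}
&B=F+zD^+,&&F=zF^++(1-z)B,\label{rel2}\\
&D^-=qQD^++\nabla F,&&F^-=F^++(z-1)\nabla B.\label{rel3}
\end{align}

Fix $r>1$ and let $\mathcal H$ be the Banach space of bounded analytic functions on $|z|<r$. A \emph{solution of radius $r$} is a solution of (a)--(c) with values in $\mathcal H$. Put
\[
(\psi_0,\dots,\psi_5)=(F,D^+,F^+,B,F^-,Q^{-1}D^-),
\]
with $\psi_{k+6}=\psi_k$ for even $k$ and $\psi_{k+6}=q\psi_k$ for odd $k$. Then
\begin{equation}\label{stokes}
\psi_{k+1}-\psi_{k-1}=S_k\psi_k,
\end{equation}
where $S_1,\dots,S_6$ are the operators $z-1$, $1$, $(z-1)\nabla$, $-Q^{-1}$, $(1-z)Q$, $-Q^{-1}\nabla$. Their norms on $\mathcal H$ are $O(r)$.

On the sector $\Omega_k=\{|\arg x-k\pi/3|\le\pi/3\}$ set $\hat\psi_k=\psi_k$ for even $k$, and $\hat\psi_k=x^{2-\ka}e^{-\theta}\psi_k$ for odd $k$. These functions are $6$-periodic in $k$, and (c) says that they are bounded at infinity. Let $\|\Psi\|$ be the largest of the suprema of $|\psi_k|$ on $|x|\le1$ and of $|\hat\psi_k|$ on $\Omega_k\cap\{|x|\ge1\}$.

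\begin{lemma}\label{reg}
We have $|\psi_k|\le C\|\Psi\|$ on each compact set. There are $c_0,c_1\in\mathcal H$ such that
\[
|\hat\psi_k(x)-c_{k\bmod2}|\le C\|\Psi\|/|x|\qquad\mbox{for }|x|\ge1,\quad|\arg x-k\pi/3|\le5\pi/12.
\]
\end{lemma}
\begin{proof}
Every point lies in two consecutive sectors, and by (\ref{stokes}) two consecutive functions determine the others. This proves the first claim.

Fix a parity, and consider the bounded function on $|x|>1$ which equals $\hat\psi_k$ on $\Omega_k$ for all $k$ of that parity. By (\ref{stokes}), its jump across a ray $\arg x=j\pi/3$ is $O(\|\Psi\|e^{-c|x|^3})$, and this bound holds for $|\arg x-j\pi/3|\le\pi/8$. Subtracting the Cauchy integrals of the three jumps leaves a function analytic at infinity. The rays may be rotated by angles up to $\pi/8$, which gives the stated sectors.
\end{proof}

Together with (\ref{rel2}), the lemma gives
\begin{equation}\label{twist}
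F(-\infty)=zF(+\infty),\qquad
\lim_{x\to+\infty}\big|x^{2-\ka}e^{-\theta}B\big|=|z|\lim_{x\to-\infty}\big|x^{2-\ka}e^{-\theta}B\big|.
\end{equation}
At $z=1$ we have $F=F^\pm$, so $F(x,1)$ is constant by Liouville's theorem.

We will twice use the following fact.
\begin{itemize}
\item[$(*)$] An entire function which is bounded for $\pi/3\le\arg x\le\pi$ and is $O(e^{-c|x|^3})$ on $\arg x=\pi/3$ vanishes identically.
\end{itemize}
Indeed, $x\mapsto x^{3/2}$ turns it into a bounded function on a half-plane whose logarithmic integral diverges.

\begin{lemma}\label{Fdet}
For fixed $r>1$ and $t$, we have $\|\Psi\|\le C\sup_{x\in\R,\,|z|<r}|F(x,z)|$.
\end{lemma}
\begin{proof}
Otherwise there are solutions of norm $1$ for which $F\to0$ on $\R$. By the maximum principle, we can choose points $z_n$, $|z_n|\to r$, at which one of the functions in (\ref{rel}) attains half of the norm. By Lemma \ref{reg} and Montel's theorem, a subsequence of these scalar functions converges, uniformly on their sectors after normalization. The limit is nonzero. It satisfies (c) and the first two relations in (\ref{rel}), with $z\ne1$ and $F\equiv0$. But then $F^\pm=(z-1)D^\pm$, and $(*)$ and its mirror image show that all the limit functions vanish.
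\end{proof}

\subsection{The flow in $t$}
We denote the running value of $t$ by $\tau$, and put
\[
L=\ka\,\partial_\tau+\partial_x^2+(\tau-x^2)\partial_x .
\]
Up to scaling, $LF=0$ is the equation of \cite{BV}. Since the jumps do not depend on $x$ or $\tau$, the operator $L$ respects (\ref{rel}). The exponent $\ka-2$ makes it respect (c) as well.

\begin{proposition}\label{flow}
A solution $\Psi$ of radius $r$ at $\tau=t$ extends uniquely to a family $\Psi(\tau)$ of such solutions, entire in $\tau$, with $L\psi_k=0$. For $\tau$ in a compact set, $\|\Psi(\tau)\|\le C\|\Psi\|$.
\end{proposition}
\begin{proof}
The equation $L\psi_k=0$ is equivalent to
\begin{align*}
&\ka\partial_\tau\hat\psi_k=-\hat\psi_k''+(x^2-\tau)\hat\psi_k',&&k\mbox{ even},\\
&\ka\partial_\tau\hat\psi_k=-x^{2-\ka}(x^{\ka-2}\hat\psi_k)''-(x^2-\tau)\hat\psi_k'+(\ka-2)\tau x^{-1}\hat\psi_k,&&k\mbox{ odd}.
\end{align*}
By Lemma \ref{reg} and Cauchy's estimates, $\hat\psi_k'=O(\|\Psi\|x^{-2})$. So the right-hand sides are $O(\|\Psi\|)$ on $\Omega_k\cap\{|x|\ge1\}$. Likewise $\partial_\tau\psi_k=O(\|\Psi\|)$ on $|x|\le1$.

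Now solve $L\psi_k=0$ by formal power series in $h=\tau-t$. The coefficients are entire and satisfy (\ref{stokes}). Fix $b>0$ and give $\mathcal H[h]/(h^n)$ the norm $\sum|a_j|b^j$. Let $\|\Psi\|_n$ be the corresponding version of $\|\Psi\|$. Multiplication by $e^{\pm hx}$ has norm at most $e^{b|x|}$. Hence Lemma \ref{reg} and the bounds just stated hold in this space, with a constant $C_b$ independent of $n$.

Thus, modulo $h^n$, the $h$-derivatives of the functions which define $\|\Psi\|_n$ are bounded by $C_b\|\Psi\|_n$. By induction, $\|\Psi\|_n\le C_{b,n}\|\Psi\|$. For $n\ge K$ we also get
\[
\|\Psi\|_n\le\|\Psi\|_K+\frac{bC_b}K\|\Psi\|_n .
\]
Taking $K>2bC_b$ bounds $\|\Psi\|_n$ uniformly in $n$. The series therefore converge for $|h|<b$, and $b$ is arbitrary.
\end{proof}

We call $\Psi(\tau)$ a \emph{flow}. Along a flow, the constant $F(x,1)$ does not depend on $\tau$.

\section{The diffusion and the $g$-function}\label{secdiff}

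\subsection{The diffusion}
Let $X$ solve
\[
dX=\ka^{-1}(\tau-X^2)\,d\tau+\sqrt{2/\ka}\,dW,
\]
and restart it at $+\infty$ whenever it explodes to $-\infty$. Its space-time generator is $L/\ka$. For the process started from $x\in(-\infty,+\infty]$ at time $t$, let $N$ be the total number of explosions and $N_T$ the number up to time $T$. Put
\[
\m F(x,t,z)=\EE_{x,t}\,z^N,\qquad\mathsf p(x,t)=\mathbb P_{x,t}(N\ge1).
\]
We use the following known results, written in our variables.
\begin{itemize}
\item $\mathsf F(+\infty,t,z)=\sum_jE_\beta(j;s)z^j$ \cite[Theorems 1.1 and 1.2]{RRV}.
\item For every starting point, almost surely $N<\infty$ and $X_\tau/\sqrt\tau\to1$ \cite[Section 3]{RRV}.
\item $1-F_\beta(s)=s^{-3\beta/4}\exp(-\frac23\beta s^{3/2}+O(\sqrt{\ln s}))$ as $s\to+\infty$ \cite{DV}. In particular,
\begin{equation}\label{tail}
\mathsf p(+\infty,\tau)\le e^{-\frac43\tau^{3/2}}\qquad\mbox{for large }\tau .
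\end{equation}
\end{itemize}
By comparison of solutions, $\mathsf p$ is nonincreasing in both arguments.

\subsection{Construction of the $g$-function}
Fix $t$, let $\ell$ be large, and put $r=e^\ell$, $A=\ell^{1/3}$. Constants $c,C$ will not depend on $\ell$. For $E>0$ define
\begin{equation}
p=\tfrac12(x^2-\tau),\qquad y=\sqrt{p^2+E},\qquad\si(x)=\int_x^{+\infty}(y-p)\,dx' .
\end{equation}
The number $\si(-\infty)$ increases with $\tau$ and $E$, and tends to $\frac43\tau_+^{3/2}$ as $E\to0$. So the condition $\si(-\infty)=\ell$ defines a decreasing function $E(\tau)$ for $\tau<T_0=(3\ell/4)^{2/3}$. Define $T=T(\ell)$ by $E(T)=A^2$, and consider $\min(t,0)\le\tau\le T$.

In this range $A^2\le E\le CA^4$ and $|\tau|\le CA^2$, and either $E\ge cA^4$ or $\tau\ge cA^2$. Thus $y\ge A$ on $\R$, and $y\asymp x^2$ for $|x|\ge CA$. With $\Theta=\ln(e+A^4/E)\le C\ln\ell$, we obtain
\begin{equation}\label{IJ}
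\frac cA\le\cI:=\int_\R\frac{dx}y\le\frac{C\Theta}A,\qquad
\cJ:=\int_\R\Big(1-\frac py\Big)dx\le CA,\qquad E'=-\frac\cJ\cI=O(A^2).
\end{equation}
Since $0\le y-|p|\le E/y$, we have at $\tau=T$
\begin{equation}\label{sigma0}
\si=\si_0+O(A\ln\ell),\qquad\si_0(x,\tau)=\int_x^\infty(\tau-x'^2)_+dx',\qquad\ell=\tfrac43T^{3/2}+O(A\ln\ell).
\end{equation}

Set $\Lambda(\tau)=\ka^{-1}\int_\tau^TE$. We claim that
\begin{equation}\label{Lambda}
\Lambda(t)+\ell/2=\Lambda_*(\ell)+o(\ell).
\end{equation}
At $\tau=0$ a beta integral gives $\ell=c_*E^{3/4}$. By (\ref{IJ}) and (\ref{sigma0}), it then suffices to show that $\int_0^{T_0}E\,d\tau=\ell^2/4\pi$. Now $\ell$ is the period of $y\,dx$ around the two upper branch points. Let $\omega$ be the modulus of the period around the two right ones. Legendre's relation reads $\ell_\tau\omega_E-\ell_E\omega_\tau=2\pi$. At fixed $\ell$ it gives $d\omega/d\tau=-2\pi\,\partial_\ell E$. We have $\omega=0$ at $\tau=T_0$, and $\omega=\ell$ at $\tau=0$ by the symmetry $x\mapsto ix$. Hence $\partial_\ell\int_0^{T_0}E\,d\tau=\ell/2\pi$, and the claim follows.

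\medskip

We now build approximate solutions of $LW=0$. Let
\[
w_1=e^{\Lambda+\si},\qquad w_2=e^{\Lambda+\ell/2+\theta-\si},\qquad W_j=w_je^{h_j},
\]
\[
h_1=-\int_x^\infty\frac{\si_{xx}+\ka\si_\tau}{2y}\,dx',\qquad h_2=h_1+\frac{\ka-2}2\ln(y+p),
\]
where $\tau$-derivatives are taken at fixed $\ell$. Since $\si(x)+\si(-x)=\ell$, the integrand is odd and $h_1(\pm\infty)=0$. Therefore $W_1,W_2$ satisfy the relations (\ref{twist}) for $F,B$, with $z=r$. Direct substitution gives
\[
LW_j/W_j=\ka h_{j,\tau}+h_{j,xx}+h_{j,x}^2 .
\]
To estimate this, note that $x/y$, $y_x/y$ and $y_\tau/y$ are $O(1)$, that $x^2/y=O(A)$, and that $\partial_\tau(p/y)=O(A/y)$. Moreover,
\[
\si_{xx}=x\Big(1-\frac py\Big),\qquad2\si_\tau=\int_x^\infty\Big(1-\frac py\Big)dx'-\frac\cJ\cI\int_x^\infty\frac{dx'}y .
\]
Thus $\si_{xx}$, $\si_\tau$ and their first derivatives in $x$ and $\tau$ are $O(A)$. It follows that $h_1$ and $h_{1,\tau}$ are $O(\Theta)$, while $h_{1,x}$ and $h_{1,xx}$ are $O(1)$. The relevant derivatives of $\ln(y+p)$ are $O(1)$; for the $\tau$-derivative use $y(y+p)\ge E/2$. We conclude that
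\begin{equation}\label{LW}
|LW_j|\le C\ln\ell\cdot W_j\qquad\mbox{on }\R\times[t,T].
\end{equation}

\subsection{Two probabilistic estimates}

\begin{lemma}\label{upper}
As $\ell\to\infty$, we have $\mathsf F(x,t,r)\le e^{o(\ell)}W_1(x,t)$, uniformly in $x$.
\end{lemma}
\begin{proof}
Define $T_1$ by $\frac43T_1^{3/2}=\ell+1$, so that $0<T_1-T=O(\ln\ell)$, and let $a=\sqrt{T_1}$. By (\ref{tail}) and the strong Markov property,
\[
\mathsf F(x,T_1,r)\le1+2r\,\mathsf p(x,T_1).
\]
We compare $X$ with the diffusion whose drift is frozen at $\tau=T_1$. Its scale density is $e^\theta$. It lies above $X$ before time $T_1$, and below $X$ when both are started at $T_1$.

Its mean passage time from $+\infty$ to $a$ is $\ka\int_a^\infty\int_x^\infty e^{\theta(x)-\theta(x')}dx'dx=o(1)$. Hence $\mathsf p(a,T_1)\le2\mathsf p(+\infty,T_1-1)\le e^{CA}/r$. From $|x|\le a$, it reaches $-a$ before $a$ with probability $\int_x^ae^\theta/\int_{-a}^ae^\theta\le\ell^Ce^{\si_0(x,T_1)}/r$. Consequently $\mathsf p(x,T_1)\le e^{CA+\si_0(x,T_1)}/r$ for all $x$, and by (\ref{sigma0}),
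\[
\mathsf F(x,T_1,r)\le e^{CA\ln\ell}e^{\si(x,T)} .
\]
If $W>0$ satisfies $W(-\infty)=rW(+\infty)$ and $LW\le\ka bW$, then $e^{-b\tau}r^{N_\tau}W(X_\tau,\tau)$ is a supermartingale. On $[T,T_1]$ we apply this to $W=e^{\si(x,T)}$, for which $LW/W=\si_{xx}+A^2+(\tau-T)\si_x\le CA^2$. On $[t,T]$ we apply it to $W_1$. The total loss is a factor $e^{CA^2\ln\ell}$.
\end{proof}

In particular, $N$ has all exponential moments, uniformly in the starting point $x$.

\begin{lemma}\label{Ulem}
Let $U(x,\tau)=\exp\big(\frac12\theta(\min(x,\sqrt\tau))-\frac13\tau^{3/2}\big)$. For fixed $x$ and $t$, as $T\to\infty$,
\[
\EE_{x,t}\big[U(X_T,T);\,N_T=0\big]=O\big(e^{-2c_\beta T^{3/2}}\big).
\]
\end{lemma}
\begin{proof}
Let $a=\sqrt\tau$ be large. The function $U\le1$ is $C^1$ and piecewise smooth. For $x<a$,
\[
LU/U=-\tfrac14(x^2-a^2)^2+x-\tfrac\ka2(x+a).
\]
For $x\le0$ this is at most $-a-\frac14a^2(x+a)^2+C|x+a|\le-a/2$. For $x\ge0$ we have $LU\le aU$ and $U\le e^{-a^3/3}$. Since $2c_\beta=\min(\frac16,\frac1{3\ka})$, it follows that $L(e^{2c_\beta a^3}U)\le2ae^{-a^3/6}$ for all $x$. This bound is integrable in $\tau$. Apply It\^o's formula from a fixed large time up to the first explosion.
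\end{proof}

\section{Existence: steepest descent as $t\to+\infty$}\label{secex}

In this section $r>1$ is fixed, and $T$ is an arbitrary large time.

\begin{proposition}\label{terminal}
For large $T$ there is a solution $\Psi^T$ of radius $r$ at $\tau=T$ such that, uniformly for $|z|<r$, we have $|F^T|\le C$ on $\R$, and $F^T\to1$ uniformly on $[0,\infty)$ as $T\to\infty$.
\end{proposition}

We use the method of Deift and Zhou, with parabolic cylinder parametrices as for Painlev\'e II \cite{DZ,FIKN}. Here infinitely many of them are linked in a chain.

\subsection{Rescaled RH problem}
Put $\xi=x/\sqrt T$, $\lb=T^{3/2}$, $\ep=e^{-4\lb/3}$. The critical points of $\theta$ are $\xi=\pm1$, and $e^\theta=\ep^{\pm1/2}$ there. We translate the two right rays so that they start at $\xi=1$, and the two left rays so that they start at $\xi=-1$. This does not affect (c).

We expand in powers of $z$, writing $F=\sum F_nz^n$ and so on, with $D^\pm_{-1}=0$. Then $\Psi$ becomes an infinite row vector, whose entries we label $1_n$ and $2_n$, $n\ge0$. By (\ref{rel}) and (\ref{rel3}), the jumps are
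\begin{align}
&F_n^\pm=F_n+D^\pm_{n-1}-D_n^\pm,&&\mbox{on the right rays},\nonumber\\
&B_n^\pm=D_n^\pm+F_n^\pm,&&\mbox{on the left rays},\nonumber\\
&D^-_{n-1}=q^nD^+_{n-1}+(q^n-1)F_n,&&\mbox{for }\xi>1,\label{jumps}\\
&D^-_{n-1}=D^+_{n-1}+(q^n-1)B_n^+,&&\mbox{for }-1<\xi<1,\nonumber\\
&F_n^-=F_n^++(q^n-1)B_n^+-(q^{n+1}-1)B^+_{n+1},&&\mbox{for }\xi<1,\nonumber\\
&B^-_n=q^nB^+_n,&&\mbox{for }\xi<-1.\nonumber
\end{align}
On $(-1,1)$ one substitutes $B_n^+=F_n^++D_n^+$. The jump matrices and their inverses are bounded band matrices. All estimates below are uniform in $n$.

\subsection{Outside parametrix}
Let $\mu_0=0$ and $\mu_n=\ka+\{(n-1)\ka\}$ for $n\ge1$, where $\{\cdot\}$ is the fractional part. Then $e^{2\pi i\mu_n}=q^n$ and $\mu_{n+1}-\mu_n\le\ka$. With $\arg(\xi\pm1)\in(0,2\pi)$, put
\[
\phi_0=1,\qquad\phi_n=(\xi+1)^{\mu_n}(\xi-1)^{1-\mu_n}\ \ (n\ge1),\qquad\tilde\phi_n=(\xi+1)^{-\mu_n}(\xi-1)^{\mu_{n+1}-1},
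\]
and multiply $\tilde\phi_n$ by $q^n$ in the lower half-plane. Define constants by
\begin{equation}\label{balance}
\alpha_0=1,\qquad\delta_n=\alpha_n\ep^{1/2}\lb^{-\mu_n},\qquad\alpha_{n+1}=\delta_n\ep^{1/2}\lb^{1-\mu_{n+1}} .
\end{equation}
Let $P^{(\infty)}$ be the diagonal matrix with $\alpha_n\phi_n$ in position $1_n$ and $\delta_n\tilde\phi_ne^\theta$ in position $2_n$. It has the diagonal parts of the jumps (\ref{jumps}).

Write $e_\pm=|e^{\theta\pm2\lb/3}|$. After conjugation by $P^{(\infty)}$, the off-diagonal entries have the following sizes, up to bounded powers of $\lb$ and $|\xi|$:
\[
\begin{array}{c|c|c|c|c}
\mbox{right rays}&\mbox{left rays}&(1,\infty)&(-1,1)&(-\infty,-1)\\\hline
e_+,\ \ep e_+&1/e_-&1/e_+&e_-,\ 1/e_+,\ \ep,\ \ep e_-&e_-,\ \ep e_-
\end{array}
\]
Outside the disks $|\xi\mp1|<1/4$, all of them are $O(e^{-c\lb(1+|\xi|)})$.

\subsection{Local parametrices}
Let $f_\nu(\zeta)=e^{\zeta^2/4}\mathrm D_{-\nu}(\zeta)$, where $\mathrm D$ is the parabolic cylinder function, and put
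\[
f_\nu^\pm(\zeta)=e^{\mp\pi i\nu}f_\nu(-\zeta),\qquad d^\pm_\nu=f^\pm_\nu-f_\nu .
\]
Then $f^-_\nu=e^{2\pi i\nu}f_\nu^+$ and $d_\nu^-=e^{2\pi i\nu}d_\nu^++(e^{2\pi i\nu}-1)f_\nu$. By \cite[Sections 12.2 and 12.9]{NIST}, uniformly for bounded $\nu$,
\begin{align*}
&f_\nu=\zeta^{-\nu}(1+O(\zeta^{-2})),&&|\arg\zeta|\le2\pi/3,\\
&d_\nu^\pm=\frac{\sqrt{2\pi}}{\Gamma(\nu)}e^{\mp\pi i\nu}\zeta^{\nu-1}e^{\zeta^2/2}(1+O(\zeta^{-2})),&&0\le\pm\arg\zeta\le\pi .
\end{align*}

Near $\xi=1$, let $\zeta(\xi)=\sqrt{2\lb}\,(\xi-1)\sqrt{(\xi+2)/3}$, so that $e^\theta=\ep^{1/2}e^{\zeta^2/2}$. For the pair $(1_n,2_{n-1})$, $n\ge1$, take $\nu=\mu_n-1\in[\ka-1,\ka)$ and set
\[
(F_n,F_n^\pm,D_{n-1}^\pm)=(f_\nu,f_\nu^\pm,d_\nu^\pm)(\zeta).
\]
This is the first row of a $2\times2$ model. The second row is obtained by replacing $\nu$ by $\nu+1$ and multiplying by $-\Gamma(\nu+1)/\sqrt{2\pi}$. The model has all the terms of (\ref{jumps}) which stay within the pair. For large $\zeta$ it equals
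\[
(I+O(\zeta^{-1}))\,{\rm diag}\big(\zeta^{-\nu},\ e^{\mp\pi i\nu}\zeta^\nu e^{\zeta^2/2}\big),\qquad\pm\Im\zeta>0 .
\]
We multiply it on the left by the quotient of $P^{(\infty)}$ and this diagonal matrix. The quotient is analytic in the disk. Its entries are of orders $\alpha_n\lb^{\nu/2}$ and $\delta_{n-1}\ep^{1/2}\lb^{-\nu/2}$, which are equal by (\ref{balance}). So the product is $(I+O(\lb^{-1/2}))P^{(\infty)}$ on the circle. The unpaired entry $1_0$ is left equal to $1$.

Near $\xi=-1$ we use $\eta=\zeta(-\xi)$, the pairs $(1_n,2_n)$, $n\ge0$, and the rows
\[
(B_n^\pm,D_n^\pm,F_n^\pm)=e^{\mp\pi i\nu}e^{-\eta^2/2}\,(f_\nu,f_\nu^\mp,-d_\nu^\mp)(\eta),\qquad\nu=\mu_n+1,\ \mu_n,
\]
normalized in the same way. The entries of the prefactor are of orders $\alpha_n\lb^{-\mu_n/2}$ and $\delta_n\ep^{-1/2}\lb^{\mu_n/2}$, which again agree.

In both disks, each omitted term of (\ref{jumps}) leads from a pair to an earlier pair. After conjugation by the sizes of the prefactors it is $O(\ep\lb^C)$. The exact jumps have product $I$ around $\xi=\pm1$, as they are relations between entire functions. We can therefore restore them by multiplying the model on the right by constant matrices in three of the four sectors. The $2\times2$ models and their inverses are $O(\lb^Ce^{\lb/12})$ in the disks, so this amounts to a left factor $I+O(e^{-\lb})$. Let $P$ be the resulting function in the disks, and $P=P^{(\infty)}$ elsewhere.

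\subsection{Final transformation}
We look for $\Psi^T=RP$, where $R$ is a row vector in $\ell^2$ tending at infinity to the basis vector $\mathbf e$ with label $1_0$. It has no jumps inside the disks. In operator norm, its jumps are $I+O(\lb^{-1/2})$ on the circles and $I+O(e^{-c\lb(1+|\xi|)})$ elsewhere. They are analytic near the contour. The Cauchy operator is bounded on Hilbert-space-valued $L^2$. Thus the Neumann series and the usual contour deformation give a solution with
\[
R(\xi)=\mathbf e+O\big(\lb^{-1/2}(1+|\xi|)^{-1}\big),\qquad\mbox{uniformly in }\xi .
\]
Since $\phi_n=O(\xi)$ and $\tilde\phi_n=O(\xi^{\ka-1})$, the entries of $RP$ obey (c). They decrease like $(\ep\lb^C)^n$, so the power series converge in $\mathcal H$ for large $T$.

On the real line, we compute $F^T$ from the entries of $RP$ by (\ref{rel}) and (\ref{rel2}). For $\xi\ge1$ only the entries $1_n$ are needed, and for $\xi\le1$ we have $e_-\le1$. Hence the terms with $n\ge1$ contribute $o(1)$, and the entry $1_0$ is $1+o(1)$. The entry $2_0$ is $o(1)$ outside the disk at $-1$. Inside that disk it is bounded, because $\mu_0=0$ and the model consists of $e^{-\eta^2/2}$ and an error function. This proves Proposition \ref{terminal}.

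\subsection{Construction of the solution}\label{construct}
Extend $\Psi^T$ to a flow by Proposition \ref{flow}. By It\^o's formula and (\ref{twist}), $z^{N_\tau}F^T(X_\tau,\tau,z)$ is a continuous local martingale. It is dominated by a multiple of $r^N$, which is integrable. Hence
\[
F^T(x,t,z)=\EE_{x,t}\big[z^{N_T}F^T(X_T,T,z)\big].
\]
Almost surely $X_T>0$ for large $T$. By Proposition \ref{terminal}, the right-hand side is uniformly bounded, and it tends to $\mathsf F(x,t,z)$ for $x\in(-\infty,+\infty]$.

By Lemma \ref{Fdet} and Proposition \ref{flow}, the norms $\|\Psi^T(\tau)\|$ are bounded, locally uniformly in $\tau\in\C$. So a subsequence converges to a flow with $F=\mathsf F$ for real $x$ and $\tau$. By Lemma \ref{reg}, this equality includes $x=+\infty$. By Lemma \ref{Fdet}, the limits for different $r$ agree, and they define a solution $\Psi^*$ of (a)--(c) which is entire in $z$ and $\tau$.

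It satisfies (\ref{formula}) and $F(x,1)=1$. Since $\si\le\ell/2$ for $x\ge0$, Lemma \ref{upper} and (\ref{Lambda}) give the bound in (d). This proves all of Theorem \ref{main} except uniqueness.

\section{Uniqueness: analysis as $z\to\infty$}\label{secun}

We return to the notation of Section \ref{secdiff}, with $T=T(\ell)$, and now write $\xi=x/A$ and $\br\xi=1+|\xi|$. Fix an integer $d>\ka$. For a flow which is entire in $z$, define
\[
m(\tau)=\sup\max\Big(\frac{|F|}{W_1},\frac{|B|}{W_2}\Big),\qquad
M(\tau)=\sup\,\br\xi^{-d}\max\Big(\frac{|F|}{w_1},\frac{|B|}{w_2}\Big),
\]
with suprema over $x\in\R$, $|z|=r$. Then $M\le\ell^Cm$. Neither quantity changes if $B$ is replaced by $B^-$.

We have to bound $m(T)$ in terms of $m(t)$. This is the ill-posed direction for the equation $LF=0$. The RH conditions will compensate by controlling the second derivative in $x$.

\subsection{Parametrices in the two half-planes}
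For a small fixed $\delta_0>0$, let
\[
\cD=\{|\Im x|\le\delta_0\sqrt E\,(A+|\Re x|)/A^2\}.
\]
In $\cD$ we have $y(x)=y(\Re x)(1+O(\delta_0))$. The weights extend analytically to $\cD$, with $h_j=O(\ln(\ell\br\xi))$.

\begin{lemma}\label{heun}
Let $\tau\in[t,T]$ and $|z|=r$. There are a number $\cE=E+O(A)$ and entire matrices $\Phi^\pm(x)$ with the following properties.
\begin{itemize}
\item[(i)] For any solution of (a)--(c), the vector $\rho^\pm=(F,B^\pm)(\Phi^\pm)^{-1}$ is entire, and is polynomially bounded for $\pm\Im x\ge0$.
\item[(ii)] In $\cD$,
\[
\Phi^\pm=\begin{pmatrix}\cos\chi&\sin\chi\\-\sin\chi&\cos\chi\end{pmatrix}(I+O(A^{-1}))\begin{pmatrix}e^{\tilde\si}&0\\0&g^\pm e^{\theta-\tilde\si+\ell/2}\end{pmatrix}.
\]
Here $\cot2\chi=p/\sqrt\cE$ with $\chi$ bounded, $\tilde\si=\si+O(1)$, and the constants $g^\pm$ satisfy $\ln|g^\pm|=O(\Theta^2)$.
\end{itemize}
\end{lemma}
\begin{proof}
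Consider the equation $u''-\theta'u'=\cE u$. By \cite{Sibuya}, it has solutions $u_k$, $k\bmod6$, such that in $|\arg x-k\pi/3|<\pi/2$ we have $u_k\to1$ for even $k$ and $u_k\sim x^{-2}e^\theta$ for odd $k$. They are entire in $\cE$, of order at most $3/4$. Consecutive solutions have Wronskian $\pm e^\theta$, and $u_{k+1}-u_{k-1}=\gamma_k(\cE)u_k$. Hence
\[
Z(\cE):=u_0(-\infty)=1+\gamma_1\gamma_2=1+\gamma_4\gamma_5 .
\]
The symmetry $u\mapsto e^{\theta(x)}u'(-x)$ gives $\gamma_1=-\cE\gamma_4$. Complex conjugation gives $\gamma_4(\cE)=-\overline{\gamma_2(\bar\cE)}$. Thus
\begin{equation}\label{Z}
Z(\cE)-1=\cE\,\gamma_2(\cE)\,\overline{\gamma_2(\bar\cE)} .
\end{equation}
Let $\mathbf u_k=(u_k,u_k'/\sqrt\cE)^T$, and put $\Phi^+=(\mathbf u_0,\mathbf u_3/\gamma_2)$ and $\Phi^-=(\mathbf u_0,-\mathbf u_3/\gamma_4)$.

Suppose that $Z(\cE)=z$. Then $u_0$, $u_2$, $u_1/\gamma_2$, $u_3/\gamma_2$ satisfy the same linear relations as $F$, $F^+$, $D^+$, $B^+$. So in each upper sector, $\rho^+$ equals $\Psi$ times the inverse of the matrix formed by the corresponding two consecutive solutions. The exponentials cancel by (c). The lower half-plane is treated in the same way. This gives (i), once $\cE$ has been found.

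\emph{Asymptotics in $\cD$.} In this step let $y$, $\tilde\si$ and $\tilde\ell=\tilde\si(-\infty)$ be formed with $\cE$ in place of $E$, and let $\chi(\pm\infty)=0$. Write $e^{-\theta/2}\mathbf u$ as the rotation matrix in (ii) applied to a vector $\mathbf v$. Then
\[
\mathbf v'=\begin{pmatrix}-y&-\chi'\\\chi'&y\end{pmatrix}\mathbf v,\qquad\chi'=-\frac{\sqrt\cE\,x}{2y^2}.
\]
The domain $\cD$ is swept out by curves $\Im x={\rm const}\cdot(A+|\Re x|)$. Along them, $\Re(y\,dx)\ge\frac12|y\,dx|$, $\int|\chi'dx|\le C$, and $|\chi'/y|\le C/A$. Put $\mathbf v=e^{\tilde\si-\theta/2}(v_1,v_2)^T$. For $u_0$ we get
\[
v_1(x)=1+\int_x^\infty\chi'v_2\,dx',\qquad v_2(x)=-\int_x^\infty e^{-2\int_x^{x'}y}\chi'v_1\,dx' .
\]
By contraction, $(v_1,v_2)=(1,0)+O(1/A)$. The same argument from $-\infty$ applies to $u_3$. We obtain the formula in (ii), with $g^+=e^{\tilde\ell-\ell/2}/(\sqrt\cE\gamma_2)$ and similarly for $g^-$. We also obtain
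\begin{equation}\label{lnZ}
\ln Z(\cE)=\tilde\ell+O(1/A).
\end{equation}
On the real line, the same estimates prove (\ref{lnZ}) for all real $\cE\ge E$.

On the disk $|\cE-E|\le10/\cI$ we have $\tilde\ell=\ell+\frac12\cI(\cE-E)+O(1/A)$ and $\tilde\si-\si=O(1)$. By Rouch\'e's theorem, this disk contains a solution of $Z(\cE)=z$.

\emph{The size of $\gamma_2$.} Let $E_j$ be the zeros of $\gamma_2$. At such a zero, $u_0$ is a bounded eigenfunction of the generator of the frozen diffusion, with equal limits at $\pm\infty$. Hence $\Re E_j\le0$.

Let $n(H)$ be the number of zeros with $|E_j|\le H$, for $H\ge E$. The ratio $|2H-E_j|^2/|H-E_j|^2$ is at least $1$, and at least $7/4$ if $|E_j|\le H$. Hadamard's factorization, (\ref{Z}), and (\ref{lnZ}) therefore give
\[
n(H)\le C\ln\frac{Z(2H)-1}{Z(H)-1}\le C+CH\int_\R\frac{dx}{\sqrt{p^2+H}} .
\]
The integral is $O(\Theta/A)$, and is $O(H^{-1/4})$ for $H\ge A^4$. Summing over $H=2^iE$ yields $\sum_j|E-E_j|^{-1}\le C\Theta^2/A$. Thus $|\gamma_2(\cE)|$ and $|\gamma_2(\bar\cE)|$ are at most $e^{C\Theta^2}|\gamma_2(E)|$, and $|\gamma_2(E)|^2\asymp r/E$. By (\ref{Z}) their product is of order $r/E$, which gives matching lower bounds. Hence $\ln|g^\pm|=O(\Theta^2)$.
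\end{proof}

By (ii), we have on $\R$
\begin{equation}\label{rho}
|\rho^\pm|\le e^{C\Theta^2}e^\Lambda M\br\xi^d .
\end{equation}
By (i) and the Phragm\'en-Lindel\"of principle, (\ref{rho}) holds throughout $\pm\Im x\ge0$. We multiply by $\Phi^\pm$, and recall that $B^-$ is obtained from $B$ by rotating the circle $|z|=r$. This gives
\begin{equation}\label{strip}
|F/w_1|+|B/w_2|\le e^{C\Theta^2}M\br\xi^d\qquad\mbox{for all }x\in\cD,\ |z|=r .
\end{equation}

\subsection{Transport to large $t$}
\begin{proposition}\label{forward}
We have $m(T)\le\exp(C\ell^{2/3}\ln^4\ell)\,m(t)$.
\end{proposition}
\begin{proof}
Let $f$ be $F/W_1$ or $B/W_2$, and let $x$ be real. The disk of radius $c\br\xi$ about $x$ lies in $\cD$. On its real diameter $|f|\le m$. By (\ref{strip}), $|f|\le me^K$ in the disk, where $K=C(\ln^2\ell+\ln\br\xi)$. The two-constants theorem gives $|f|\le Cm$ in the concentric disk which is $K$ times smaller. Hence
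\[
|f_{xx}|\le CmK^2\br\xi^{-2}\le Cm\ln^4\ell .
\]
With $W$ the corresponding weight, $f$ satisfies
\[
\ka f_\tau+\big(\tau-x^2+2W_x/W\big)f_x=-f_{xx}-(LW/W)f .
\]
By (\ref{LW}), the right-hand side is $O(m\ln^4\ell)$. The coefficient of $f_x$ is real, and equals $-2y+O(1)$ for $W_1$ and $2y+O(1)$ for $W_2$. So the characteristics run around the circle $\R\cup\{\infty\}$. Since $|z|=r$, (\ref{twist}) shows that $|f|$ is continuous when they pass through $\infty$. Integration along them gives
\[
m(\tau)\le m(t)+C\ln^4\ell\int_t^\tau m .
\]
The function $m$ is locally bounded by Proposition \ref{flow}, and $T-t\le CA^2$. Gronwall's inequality completes the proof.
\end{proof}

Next we show that $m(t)$ is controlled by the quantity in (d).

\begin{lemma}\label{initial}
As $\ell\to\infty$, we have $m(t)\le\mathsf M(\ell)\,e^{-\Lambda_*(\ell)+o(\ell)}$.
\end{lemma}
\begin{proof}
At $\tau=t$ we have $E\asymp A^4$ and $\Theta=O(1)$. Put
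\[
m_0=\sup_{x\in\R,\,|z|=r}\max\big(|F|/w_1,\ \br\xi^{2-\ka}|B|/w_2\big),
\]
so that $m\le\ell^Cm_0$.

\emph{Step 1: $m_0\le CM$.} Only $|\xi|\ge2K$ needs attention, where $K$ is a large constant. Let $\si_\infty$ be the continuation of $\si$ from the positive axis to $|\xi|\ge K$. It is single-valued and $O(\ell)$, and equals $\si-\ell$ on the negative axis. The contraction argument of Lemma \ref{heun} applies in $\Omega_k\cap\{|\xi|\ge K\}$, along paths on which $\Re\theta$ is monotone. It gives $\mathbf u_k=O(e^{\si_\infty})$ for even $k$ and $\mathbf u_k=O(E^{-1/2}e^{\theta-\si_\infty})$ for odd $k$. By (\ref{rho}), the functions
\[
\psi_ke^{-\Lambda-\si_\infty}\quad(k\mbox{ even}),\qquad r^{1/2}\xi^{2-\ka}\psi_ke^{-\Lambda-\theta+\si_\infty}\quad(k\mbox{ odd})
\]
are therefore $O(M|\xi|^{d+2})$ in these sectors. By (\ref{stokes}), their jumps are $O(Me^{C\ell-c\ell|\xi|^3})$. By (c), they are bounded at infinity. Subtract the Cauchy integrals of the jumps as in Lemma \ref{reg}, and apply the maximum principle in $|\xi|\ge2K$. This shows that the functions are $O(M)$ there. Now (\ref{rel2}) gives $m_0\le CM$.

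\emph{Step 2: for every $\delta>0$ and large $\ell$,}
\begin{equation}\label{uc}
M\le C_\delta\sup_{0\le\xi\le\delta,\ |z|=r}|F|/w_1 .
\end{equation}
Otherwise there are $\ell_n\to\infty$ and solutions with $M=1$ for which this supremum tends to $0$. By Step 1, and since $d>\ka$, the supremum defining $M$ is attained at points $(\xi_n,z_n)$ with $\xi_n$ bounded. Consider $e^{-\Lambda}\rho^+$ at $z=z_n$, as a function of $\xi$. By (\ref{rho}) and (\ref{strip}), it is locally bounded in a fixed neighborhood of the closed upper half-plane. It is bounded away from zero at $\xi_n$. So a subsequence converges to an analytic vector $\rho\not\equiv0$.

On $[0,\delta]$ we have $\rho_1=\rho_2\tan\chi$, where in the limit $\tan\chi$ is a constant multiple of
\[
\sqrt{\xi^4/4+c_*^{-4/3}}-\xi^2/2 .
\]
This function has branch points in the upper half-plane, whereas $\rho$ is single-valued. Hence $\rho\equiv0$, a contradiction.

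On $[0,\delta]$ we have $\si\ge\ell/2-C\delta\ell$. Since $\delta$ is arbitrary, the lemma follows from Step 1, (\ref{uc}), and (\ref{Lambda}).
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{minimal}}
By Proposition \ref{forward} and Lemma \ref{initial}, every solution of (a)--(c) satisfies
\begin{equation}\label{key}
m(T)\le\mathsf M(\ell)\,e^{-\Lambda_*(\ell)+o(\ell)} .
\end{equation}
For $\Psi^*$ we have $F(+\infty,T,1)=1=W_1(+\infty,T)$. The maximum principle in $z$ gives $m(T)\ge1$. Together with (d), this proves the first claim of Theorem \ref{minimal}.

Now let $\Psi$ solve (a)--(c), and suppose that $\ln\mathsf M(\ell)\le\Lambda_*(\ell)+c_\beta\ell$ along a sequence $\ell\to\infty$. After subtracting a multiple of $\Psi^*$, we may assume that $F(x,1)=0$. By (\ref{key}), $m(T)\le e^{c_\beta\ell+o(\ell)}$ along the sequence. We must show that $\Psi=0$.

If not, then by Lemma \ref{Fdet} there is a least $n$ for which the Taylor coefficient $F_n(x,\tau)$ of the flow is not identically zero. For $j<n$, (\ref{rel}) gives $F_j^+=D^+_{j-1}-D_j^+$. Induction and $(*)$ show that $D_j^+=0$ for $j<n$. Hence $B_n=F_n$.

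We estimate this function at $\tau=T$ in two ways. Cauchy's inequality gives $|F_j|\le r^{-j}mW_1$. Since $\sum_jF_j=0$, also $|F_0|\le2r^{-1}mW_1$. Therefore
\[
|F_n(x,T)|\le2m(T)\min\big(r^{-1}W_1,\ W_2\big).
\]
We use the first bound for $x\ge-\sqrt T$ and the second for $x\le-\sqrt T$. By (\ref{sigma0}), they equal $U^2$ up to a factor $e^{o(\ell)}$ and, in the second case, a power of $|x|$. Here $U$ is the function of Lemma \ref{Ulem}. The power of $|x|$ is absorbed by one factor $U$, so
\[
|F_n(x,T)|\le e^{c_\beta\ell+o(\ell)}\,U(x,T),\qquad x\in\R .
\]
The function $F_n$ solves $LF_n=0$ and is bounded on bounded time intervals. By (\ref{twist}) and the minimality of $n$, it vanishes at $x=-\infty$. Thus, for any fixed real $x$ and $\tau$, It\^o's formula and Lemma \ref{Ulem} give
\[
|F_n(x,\tau)|=\big|\EE_{x,\tau}[F_n(X_T,T);\,N_T=0]\big|\le\exp\big(c_\beta\ell-2c_\beta T^{3/2}+o(\ell)\big).
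\]
Since $T^{3/2}\sim3\ell/4$, the right-hand side tends to $0$. So $F_n\equiv0$, a contradiction.

This proves Theorem \ref{minimal}. In particular, a solution of (a)--(d) is a multiple of $\Psi^*$, and the condition $\Psi_1(x,1)=1$ makes it equal to $\Psi^*$. With Section \ref{construct}, this completes the proof of Theorem \ref{main}.

\end{document}
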